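# Integrable Maps and Convergent Normal Forms

Claude

*Autonomous unpublished manuscript*

## Introduction

Many questions in Mechanics and Geometry come down to iterating a map near a fixed point. The return map of a periodic motion, a billiard near a closed trajectory and a nonlinear recurrence near an equilibrium are all of this kind. Since H. Poincaré, H. Dulac and G. Birkhoff, one studies such a map by removing from its Taylor series, degree after degree, all the terms that are not resonant. What remains is called a *normal form*. Unfortunately the change of variables is only a formal series, and it often diverges.

For vector fields, it was gradually understood that *integrability* rules this divergence out. H. Rüssmann (1964) and J. Vey (1978) treated non-degenerate Hamiltonian systems. H. Ito (1989, 1992), then T. Kappeler, Y. Kodama and A. Némethi (1998), allowed degenerate first integrals provided that there are few resonances. Finally N. T. Zung (2002, 2005) proved that an analytic integrable vector field has a convergent normalization at every equilibrium, with no further hypothesis.

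For maps the picture has remained incomplete, because discrete time brings two difficulties of its own. The multipliers may be roots of unity, in which case the normal form is governed in part by a finite group. Moreover the unipotent part of a map is the time-one map of a formal vector field, its *logarithm*, and this series may diverge even in one variable and in the absence of small divisors. The existing theorems restrict either the multipliers or the singular level set of the first integrals. Does every integrable map have a convergent normalization? Does its logarithm converge? Is one of its iterates the time-one map of an analytic flow?

We answer all three questions in the affirmative. Nothing is assumed on the multipliers or on the singularity of the first integrals, which may even be meromorphic. The answers follow from a description of the whole symmetry group of an integrable system at a point. That description rests on one statement: a formal infinitesimal symmetry converges as soon as its time-one map does.

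The first chapter recalls the formal theory and describes the formal symmetries of an integrable system. In the second chapter we state and prove the main results, apply them to symplectic maps, and test the hypotheses on examples.

# Chapter 1. Formal symmetries of integrable systems

## 1.1 Formal diffeomorphisms and normal forms

We write $\mathscr O$ and $\widehat{\mathscr O}$ for the rings of convergent and formal power series at $0\in\mathbb C^n$, and $\mathscr M$ and $\widehat{\mathscr M}$ for their fields of fractions. All diffeomorphisms, convergent or formal, fix the origin. Their $N$-jets form a linear algebraic group $J_N$.

A formal vector field $V$ vanishing at the origin has a formal flow $\exp(sV)$, $s\in\mathbb C$, whose Taylor coefficients are entire functions of $s$. If $V$ converges then so does its flow, on a neighborhood of $0$ which can be chosen uniformly for bounded $s$.

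The Jordan decompositions in the groups $J_N$ are compatible with one another. Hence a formal diffeomorphism is uniquely a product
$$\varphi=\varphi_s\circ\varphi_u=\varphi_u\circ\varphi_s$$
where the jets of $\varphi_s$ are semisimple and those of $\varphi_u$ are unipotent. There is a unique formal vector field $\log\varphi_u$ with nilpotent linear part whose time-one map is $\varphi_u$. We refer to [MR] for these facts and to [Hu] for algebraic groups.

**Definition 1.1.1.** A diffeomorphism $\varphi$ is in *Poincaré–Dulac normal form* if $\varphi_s$ is linear. Equivalently, $\varphi$ commutes with the semisimple part of $D\varphi(0)$. When $\varphi$ is symplectic and the coordinates are canonical, one speaks of a *Birkhoff normal form*.

## 1.2 Integrable structures

We use the notion of integrability of O. Bogoyavlenskij [Bo], with meromorphic data.

**Definition 1.2.1.** An *integrable structure* on $(\mathbb C^n,0)$ consists of germs of meromorphic vector fields $X_1,\dots,X_p$ and of meromorphic functions $F_1,\dots,F_q$, with $p+q=n$, such that
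$$[X_i,X_j]=0,\qquad X_i(F_j)=0,\qquad X_1\wedge\dots\wedge X_p\not\equiv0,\qquad dF_1\wedge\dots\wedge dF_q\not\equiv0 .$$
The structure may also include a holomorphic symplectic form, or a nowhere vanishing holomorphic volume form, denoted by $\omega$. A *symmetry* is a diffeomorphism preserving each $X_i$, each $F_j$, and $\omega$ if it is present. A germ of biholomorphism is *integrable* if it is a symmetry of some integrable structure.

**Example 1.** A symplectic map of $(\mathbb C^{2d},0)$ which preserves $d$ independent meromorphic functions in involution is integrable. One takes for the $X_i$ their Hamiltonian vector fields. This is integrability in the sense of Liouville.

**Example 2.** A map preserving a volume form $\omega$ and $n-1$ independent meromorphic functions is integrable. One defines $X_1$ by $\iota_{X_1}\omega=dF_1\wedge\dots\wedge dF_{n-1}$.

Let us fix an integrable structure. We denote by $\widehat G$ the group of its formal symmetries and by $G$ the subgroup of the convergent ones. We denote by $\widehat{\mathfrak g}$ the Lie algebra of formal vector fields which vanish at $0$ and whose Lie derivative annihilates the structure, and by $\mathfrak g$ the subalgebra of the convergent ones.

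**Proposition 1.2.2.** *The following two items hold.*

1. *Every $V\in\widehat{\mathfrak g}$ is of the form $\sum a_iX_i$, with $a_i\in\widehat{\mathscr M}$ and $X_j(a_i)=0$ for all $i,j$. In particular $\widehat{\mathfrak g}$ is abelian.*
2. *The group $\widehat G$ has an abelian normal subgroup of finite index*
$$\widehat G^0=T\times\exp(\widehat{\mathfrak n}).$$
*Here $T$ is an algebraic torus whose elements have semisimple jets, and $\widehat{\mathfrak n}$ is the space of elements of $\widehat{\mathfrak g}$ with nilpotent linear part. The Lie algebra $\mathfrak t$ of $T$ has a basis of vector fields $E$ such that $\exp(E)=\mathrm{id}$, and $\widehat{\mathfrak g}=\mathfrak t\oplus\widehat{\mathfrak n}$.*

*Proof.* The common kernel of the $dF_j$ in $\widehat{\mathscr M}^{\,n}$ has dimension $p$, so the $X_i$ form a basis of it. Hence $V=\sum a_iX_i$. The relation $0=[X_j,V]=\sum_iX_j(a_i)X_i$ gives $X_j(a_i)=0$, and two vector fields of this form commute.

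For the second item we clear denominators. If $F=P/Q$ and $X=Y/Q'$ with $P,Q,Q',Y$ holomorphic, the invariance of $F$ and of $X$ under $\varphi$ reads
$$(P\circ\varphi)\,Q=P\,(Q\circ\varphi),\qquad (Q'\circ\varphi)\,D\varphi\cdot Y=Q'\,(Y\circ\varphi).\tag{1}$$
These identities, together with $\varphi^*\omega=\omega$, amount to polynomial equations, each involving finitely many Taylor coefficients of $\varphi$. Therefore $\widehat G=\varprojlim G_N$, where $G_N$ is the Zariski closure of the image of $\widehat G$ in $J_N$. The morphism $G_{N+1}\to G_N$ has a closed and dense image, so it is onto, and so is its differential.

A formal vector field vanishing at $0$ belongs to $\widehat{\mathfrak g}$ if and only if its flow lies in $\widehat G$. One implication is obtained by differentiating. For the other, the equations hold for $\exp(sV)$ to infinite order at $s=0$, and their coefficients are entire in $s$. Thus $\widehat{\mathfrak g}=\varprojlim\operatorname{Lie}(G_N)$, and $\widehat{\mathfrak g}$ maps onto each $\operatorname{Lie}(G_N)$.

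By the first item the identity component $G_N^0$ is commutative. It is then the product of a torus $T_N$ and of a unipotent group. The kernel of $G_N\to G_1$ is unipotent, hence connected. It follows that $G_N^0$ is the preimage of $G_1^0$, and that $T_N\to T_1$ is an isomorphism. We set $\widehat G^0=\varprojlim G_N^0$ and $T=\varprojlim T_N$. The index of $\widehat G^0$ is that of $G_1^0$ in $G_1$, which is finite. Finally, the kernel of the exponential map of a torus spans its Lie algebra. ∎

# Chapter 2. The symmetry group of an integrable structure

## 2.1 Introduction and main results

### 2.1.1 Purpose

Proposition 1.2.2 is purely formal. Our purpose is to show that *it remains true for convergent symmetries*, and to deduce from this the normal form of an integrable map.

Let us first recall what is known. For vector fields, the results of [Ru, Ve, I1, I2, KKN] culminated in Zung's theorems [Z1, Z2], which he extended to meromorphic data in [Z4].

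For maps, Ito [I1] proved the convergence of the Birkhoff normalization of a Liouville integrable symplectic map with non-resonant multipliers. With other definitions of integrability, X. Zhang [Zh] obtained normalization and embedding theorems for maps with $n-1$ first integrals, and K. Jiang and L. Stolovitch [JS] obtained normalization theorems for commuting families. Both works put conditions on the linear parts.

The closest result is that of Zung [Z3]. He studied the automorphism group of an analytic integrable system near a singular orbit, and showed that it is a finite extension of the group of flows, under a *finite type* hypothesis on the singularity. Hypotheses of this kind are still needed in the degenerate case according to the recent survey [Z5]. As far as we know, the three questions of the Introduction have remained open in general.

### 2.1.2 Main results

The first theorem involves no first integral.

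**Theorem 2.1.1.** *Let $X_1,\dots,X_p$ be pairwise commuting germs of meromorphic vector fields, linearly independent over $\mathscr M$. Let $V$ be a formal vector field vanishing at $0$, of the form $V=\sum a_iX_i$ with $a_i\in\widehat{\mathscr M}$ and $X_j(a_i)=0$ for all $i,j$. If $\exp(V)$ converges, then $V$ converges.*

For an integrable structure, we keep the notation of Section 1.2 and set $\mathfrak n=\mathfrak g\cap\widehat{\mathfrak n}$.

**Theorem 2.1.2.** *For every integrable structure:*

1. *the torus $T$ and its Lie algebra are convergent, and $\exp(\mathfrak g)=T\times\exp(\mathfrak n)$ is an abelian normal subgroup of finite index in $G$;*
2. *one has $G=H\ltimes\exp(\mathfrak n)$, where $H$ is a finite extension of $T$, and there are holomorphic coordinates in which $H$ is linear and $\omega$, if present, has constant coefficients.*

We can now answer the questions of the Introduction.

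**Theorem 2.1.3.** *Let $\varphi$ be an integrable germ of biholomorphism.*

1. *The series $\varphi_s$, $\varphi_u$ and $N=\log\varphi_u$ converge, and they preserve the integrable structure.*
2. *There are holomorphic coordinates in which $\varphi$ is in Poincaré–Dulac normal form and $\omega$, if present, has constant coefficients. In these coordinates*
$$\varphi=S\circ\exp(N),\qquad S \text{ linear and semisimple},\qquad S_*N=N.$$
3. *There is an integer $k\geq1$, depending only on the structure, such that $\varphi^k=\exp(V)$ for some $V\in\mathfrak g$.*

*If $\varphi$ and the structure are real, then $\varphi_s$ and $N$ are real, the coordinates can be chosen real, and $\varphi^{2k}$ is the time-one map of a real element of $\mathfrak g$.*

One might object that a map is only the return map of its suspension, so that the theory of vector fields should apply. However the suspension has a periodic orbit and no equilibrium there. Besides, the theorems of [Z1, Z2] produce a connected torus, and a torus gives no information on a map which is tangent to the identity. It is the convergence of the logarithm that settles this case, and that gives access to the roots of unity as well.

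Let us indicate where the ideas of the proof come from. We compute the coefficients $a_i$ as the times needed to travel from a point to its image. For closed paths this is the classical period formula, on which Zung's proofs rely. We carry out this computation in a small cone only, after rescaling. We then use the fact that a formal series converges if it converges at one point of a blow-up, a principle familiar from the work of J.-F. Mattei and R. Moussu [MM]. No estimate near the singular set is needed.

## 2.2 Proof of the main results

### 2.2.1 Rescaling

For an open set $\Omega\subset\mathbb C^n$, let $\mathscr O(\Omega)(\!(\varepsilon)\!)$ be the ring of formal Laurent series in $\varepsilon$ whose coefficients are holomorphic on $\Omega$. We say that such a series $g$ *converges at* $u\in\Omega$ if, for some $k$, the series $\varepsilon^kg$ is the expansion of a function holomorphic near $(0,u)\in\mathbb C\times\mathbb C^n$.

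Given $f\in\widehat{\mathscr O}$ with homogeneous components $f_j$, we set
$$f^\sharp(\varepsilon,u)=f(\varepsilon u)=\sum_j\varepsilon^jf_j(u).$$
If $Q_m$ is the first non-zero component of $Q$, then $Q^\sharp$ is invertible over the open set $\{Q_m\neq0\}$. Hence every $f\in\widehat{\mathscr M}$ defines a series $f^\sharp$ over the complement of an algebraic hypersurface. When $f\in\mathscr M$, the hypersurface can be chosen so that $f^\sharp$ converges at every point of its complement.

For a vector field $X=\sum X^l\partial_{x_l}$ and a diffeomorphism $\psi$ we set
$$X^\sharp=\varepsilon^{-1}\sum_lX^l(\varepsilon u)\,\partial_{u_l},\qquad\psi^\sharp(\varepsilon,u)=\varepsilon^{-1}\psi(\varepsilon u).$$
These operations are compatible with brackets, with the action of vector fields on functions, and with flows.

**Lemma 2.2.1.** *Let $f\in\widehat{\mathscr O}$. If $f^\sharp$ converges at one point $u_0$, then $f$ converges.*

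*Proof.* By Cauchy's inequalities in $\varepsilon$, there are $C>0$ and $0<r\leq1$ such that $|f_j|\leq Cr^{-j}$ on the polydisc of radius $r$ centered at $u_0$, for all $j$. Write
$$f_j(u)=\sum_{|\alpha|\leq j}c_\alpha(u-u_0)^\alpha.$$
Cauchy's inequalities in $u$ give $|c_\alpha|\leq Cr^{-2j}$. On the unit polydisc centered at $0$ we obtain
$$|f_j|\leq C\,(j+1)^n\,r^{-2j}\,\big(1+\|u_0\|_\infty\big)^j.$$
Since $f_j$ is homogeneous of degree $j$, the series $\sum f_j$ converges near $0$. ∎

### 2.2.2 A fundamental lemma on time functions

Let $X_1,\dots,X_p$ be as in Theorem 2.1.1. By a *system of time functions* over an open set $\Omega'$ we mean series $t_1,\dots,t_p\in\mathscr O(\Omega')(\!(\varepsilon)\!)$ which converge at every point of $\Omega'$ and satisfy
$$X_j^\sharp(t_i)=\delta_{ij}.$$

**Lemma 2.2.2.** *There is an algebraic hypersurface of $\mathbb C^n$ whose complement $\Omega$ has the following properties.*

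1. *The $X_i^\sharp$ converge at every point of $\Omega$. The planes that they span for $\varepsilon\neq0$ extend to a regular holomorphic foliation $\mathcal T$ of a neighborhood of $\{0\}\times\Omega$, tangent to the slices $\varepsilon=\mathrm{const}$. We denote by $\mathcal T_0$ its restriction to $\varepsilon=0$.*
2. *Let $V$ be a formal vector field vanishing at $0$, with linear part $A$, which is a combination of the $X_i$ over $\widehat{\mathscr M}$. Then the linear vector field $u\mapsto Au$ is tangent to $\mathcal T_0$.*
3. *Let $\gamma:[0,1]\to\Omega$ be a path in a leaf of $\mathcal T_0$. There are a subdivision $0=s_0<\dots<s_m=1$ and systems of time functions $t^{(b)}$ near $\gamma([s_{b-1},s_b])$, for $1\leq b\leq m$, such that $t^{(b)}=t^{(b+1)}$ near $\gamma(s_b)$ for $b<m$.*

*Proof.* Among the $p\times p$ minors of the matrix of components of the $X_i^\sharp$, choose one of smallest order in $\varepsilon$. Up to renumbering the coordinates, it is the determinant of the block $B$ formed by the first $p$ components. Write
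$$\det B=\varepsilon^d\big(\mu(u)+O(\varepsilon)\big),$$
where $\mu$ is a non-zero rational function. We choose $\Omega$ so that the $X_i^\sharp$ converge at all its points and $\mu$ does not vanish on it. Then $B^{-1}$ converges at all points of $\Omega$.

The vector fields $Y_j=\sum_i(B^{-1})_{ji}X_i^\sharp$ are of the form
$$Y_j=\partial_{u_j}+\sum_{l>p}Y_j^l\,\partial_{u_l}.$$
By Cramer's rule each $Y_j^l$ is, up to sign, the quotient of a minor by $\det B$. By our choice of minor it has no pole along $\varepsilon=0$. Hence the $Y_j$ are holomorphic and independent near $\{0\}\times\Omega$. The distribution that they span is involutive for $\varepsilon\neq0$, hence everywhere. This proves the first item.

For the second item, $V^\sharp$ is a combination of the $Y_j$, and the coefficients can only be its first $p$ components. These have no pole in $\varepsilon$. Setting $\varepsilon=0$, we get $Au=\sum_{j\leq p}(Au)_j\,Y_j(0,u)$.

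Let us turn to the third item. By the theorem of Frobenius, each point of $\{0\}\times\Omega$ is the center of a polydisc with coordinates $(\varepsilon,h,y)\in\mathbb C\times\mathbb C^{n-p}\times\mathbb C^p$ in which $\mathcal T$ is spanned by the $\partial_{y_l}$. Let $\theta_i=\sum_l\theta_{il}\,dy_l$ be the leafwise one-forms dual to the $X_i^\sharp$. They become holomorphic after multiplication by a power of $\varepsilon$, since the same is true of $B^{-1}$. They are closed along the leaves because the $X_i^\sharp$ commute. Therefore
$$t_i(\varepsilon,h,y)=\int_0^1\sum_l\theta_{il}(\varepsilon,h,ry)\,y_l\,dr$$
defines a system of time functions on the polydisc.

Choose the subdivision so that each arc $\gamma([s_{b-1},s_b])$ lies in one of these polydiscs. This gives systems $t^{(b)}$, which we now adjust one after the other. Suppose that $t^{(1)},\dots,t^{(b)}$ already agree at the junctions, and use the coordinates of the next polydisc. Near $\gamma(s_b)$, the difference $t^{(b)}-t^{(b+1)}$ is annihilated by the $X_j^\sharp$. So it is a function $g(\varepsilon,h)$, with a pole of finite order along $\varepsilon=0$. Since $\gamma$ lies in a leaf, $h$ is constant on $\gamma([s_b,s_{b+1}])$. Thus $g$ is defined near this whole arc, and we may replace $t^{(b+1)}$ by $t^{(b+1)}+g$. ∎

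### 2.2.3 Convergence of the logarithm

We now prove Theorem 2.1.1. Let $A$ be the linear part of $V$. We enlarge the hypersurface $Z=\mathbb C^n\setminus\Omega$ of Lemma 2.2.2 so that the $a_i^\sharp$ are defined over $\Omega$. The proof has three steps.

**Choice of a path.** The set of points $u$ such that $e^{sA}u\in Z$ for some $s\in[0,1]$ is the image of $[0,1]\times Z$ under a smooth map. Since $[0,1]\times Z$ has real dimension $2n-1$, this set has measure zero. We choose $u_0$ outside it, and set
$$\gamma(s)=e^{sA}u_0,\qquad s\in[0,1].$$
This path stays in $\Omega$, and it lies in a leaf of $\mathcal T_0$ by the second item of Lemma 2.2.2. Let $t^{(1)},\dots,t^{(m)}$ be time functions along $\gamma$, as given by the third item.

By compactness there is a ball $\Omega_0$ around $u_0$ with the following two properties. For $s\in[s_{b-1},s_b]$, the set $e^{sA}\Omega_0$ lies in $\Omega$ and in the domain of $t^{(b)}$. For $b<m$, the systems $t^{(b)}$ and $t^{(b+1)}$ agree on $e^{s_bA}\Omega_0$.

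**Following the formal flow.** Let $\Phi_s=\exp(sV)$. Then
$$\Phi_s^\sharp(\varepsilon,u)=e^{sA}u+\sum_{k\geq1}\varepsilon^k\,\Phi_{s,k}(u),$$
where each $\Phi_{s,k}$ is polynomial in $u$ and entire in $s$. Let $g$ be a Laurent series in $\varepsilon$ whose coefficients are holomorphic on an open set containing $e^{sA}\Omega_0$, for all $s$ in some interval. Expanding these coefficients at $e^{sA}u$ defines a series $g\circ\Phi_s^\sharp\in\mathscr O(\Omega_0)(\!(\varepsilon)\!)$. Each of its coefficients is a finite sum, and the chain rule gives, coefficient by coefficient,
$$\frac{d}{ds}\big(g\circ\Phi_s^\sharp\big)=\big(V^\sharp g\big)\circ\Phi_s^\sharp.\tag{2}$$

By hypothesis $V(a_i)=\sum_ja_jX_j(a_i)=0$. Applying (2) to $a_i^\sharp$, we find that $a_i^\sharp\circ\Phi_s^\sharp=a_i^\sharp$ for all $s\in[0,1]$. On the other hand $V^\sharp(t_i^{(b)})=a_i^\sharp$. Applying (2) to $t_i^{(b)}$, we obtain
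$$\frac{d}{ds}\big(t_i^{(b)}\circ\Phi_s^\sharp\big)=a_i^\sharp\qquad\text{for }s\in[s_{b-1},s_b].$$
We integrate over each interval and add the results. The intermediate terms cancel, and there remains
$$a_i^\sharp=t_i^{(m)}\circ\Phi_1^\sharp-t_i^{(1)}\qquad\text{in }\mathscr O(\Omega_0)(\!(\varepsilon)\!).\tag{3}$$

**Convergence.** The flow now appears only at time one. Since $\Phi_1$ converges, the map $(\varepsilon,u)\mapsto\big(\varepsilon,\Phi_1^\sharp(\varepsilon,u)\big)$ is holomorphic near $(0,u_0)$, and it sends this point to $(0,\gamma(1))$. The series $t_i^{(m)}$ converges at $\gamma(1)$, and $t_i^{(1)}$ converges at $u_0$. By (3), each $a_i^\sharp$ converges at $u_0$. Hence so do the components of $V^\sharp=\sum a_i^\sharp X_i^\sharp$. Lemma 2.2.1, applied to each component of $V$, shows that $V$ converges. ∎

### 2.2.4 The group of convergent symmetries

We prove Theorem 2.1.2. By the first item of Proposition 1.2.2, Theorem 2.1.1 applies to every element of $\widehat{\mathfrak g}$. The algebra $\mathfrak t$ has a basis of vector fields $E$ with $\exp(E)=\mathrm{id}$, and the identity certainly converges. So $\mathfrak t\subset\mathfrak g$, and $T=\exp(\mathfrak t)\subset G$.

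Now let $t\circ\exp(N)$ be a convergent element of $\widehat G^0$, with $t\in T$ and $N\in\widehat{\mathfrak n}$. Then $\exp(N)$ converges, and by Theorem 2.1.1 so does $N$. We have shown that
$$G^0:=G\cap\widehat G^0=T\times\exp(\mathfrak n)=\exp(\mathfrak g).$$
This subgroup is normal and has finite index in $G$, which proves the first item.

The subgroups $T$ and $\exp(\mathfrak n)$ consist respectively of the semisimple and of the unipotent elements of $G^0$, so both are normal in $G$. Thus $G/T$ is an extension of the finite group $\Gamma=G/G^0$ by $\exp(\mathfrak n)\simeq\mathfrak n$. Since $\mathfrak n$ is a vector space over $\mathbb Q$, we have $H^2(\Gamma,\mathfrak n)=0$, and the extension splits. Let $H\subset G$ be the preimage of a splitting. Then $G=H\ltimes\exp(\mathfrak n)$, and $H/T\simeq\Gamma$. The second item now follows from the next lemma, which combines Bochner's averaging with Moser's trick.

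**Lemma 2.2.3.** *Let $H$ be a subgroup of $G$ containing $T$ with finite index. There are holomorphic coordinates in which $H$ is linear and $\omega$, if present, has constant coefficients. If the structure is real and $H$ is stable under complex conjugation, the coordinates can be chosen real.*

*Proof.* Let $E_1,\dots,E_r$ be a basis of the kernel of $\exp:\mathfrak t\to T$. The maximal compact subgroup $K$ of $T$ consists of the maps $\exp(\sum s_aE_a)$ with $s\in[0,1]^r$. These are defined on a common neighborhood of $0$ and depend continuously on $s$. Hence
$$L_1=\int_KDg(0)^{-1}\circ g\;dg$$
is holomorphic and tangent to the identity, and $L_1\circ g=Dg(0)\circ L_1$ for all $g\in K$. In the coordinates $L_1$ the vector fields $E_a$ are linear, and so is all of $T$.

In these coordinates, the germ $Dh(0)^{-1}\circ h$ depends only on the coset $Th$ of $h\in H$. Let $L_2$ be its average over the finitely many cosets. Then $L_2$ is tangent to the identity, and $L_2\circ h=Dh(0)\circ L_2$ for all $h\in H$. We may thus assume that $H$ is linear.

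Let $\omega_0$ be the constant form $\omega(0)$, which is $H$-invariant. The radial homotopy operator commutes with linear maps. It gives an $H$-invariant form $\beta$, vanishing to second order at $0$, such that $d\beta=\omega-\omega_0$. Set $\omega_\tau=\omega_0+\tau\,d\beta$, and define $W_\tau$ by $\iota_{W_\tau}\omega_\tau=-\beta$. The flow of $W_\tau$ exists near $0$ for $0\leq\tau\leq1$ and commutes with $H$. At time one it pulls $\omega$ back to $\omega_0$.

In the real case, complex conjugation preserves $T$, the group $K$ with its Haar measure, and $H$. Hence $L_1$, $L_2$ and $W_\tau$ are real. ∎

### 2.2.5 Normal forms

We prove Theorem 2.1.3. Let $k$ be the index of $G^0$ in $G$. Then $\varphi^k\in G^0=\exp(\mathfrak g)$, which is the third item. More precisely, there are unique $t\in T$ and $N\in\mathfrak n$ such that
$$\varphi^k=t\circ\exp(kN).$$
Conjugation by $\varphi$ fixes $\varphi^k$ and preserves both $T$ and $\exp(\mathfrak n)$. By uniqueness it fixes $t$ and $N$.

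Set $\sigma=\varphi\circ\exp(-N)$. This is a convergent symmetry which commutes with $\exp(N)$, and $\sigma^k=t$. The jets of $\sigma$ are therefore semisimple. By uniqueness of the Jordan decomposition, $\sigma=\varphi_s$ and $\exp(N)=\varphi_u$. This proves the first item.

The group generated by $T$ and $\varphi_s$ contains $T$ with finite index. Lemma 2.2.3 provides holomorphic coordinates in which $\varphi_s$ is linear and $\omega$ is constant. This is the second item.

Assume finally that $\varphi$ and the structure are real. By uniqueness, $t$, $N$ and $\varphi_s$ are real, so the real case of Lemma 2.2.3 applies. The group of real points of $T$ is a product of copies of $\mathbb R^*$, $S^1$ and $\mathbb C^*$. Hence $t^2$ lies in its identity component, and $t^2=\exp(E)$ for a real $E\in\mathfrak t$. Then $\varphi^{2k}=\exp(E+2kN)$. ∎

## 2.3 Applications and limits of the results

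### 2.3.1 Symplectic maps

The following statement contains the Liouville integrable case, where the level sets are Lagrangian. It also contains the superintegrable case, where they are smaller.

**Corollary 2.3.1.** *Let $\varphi$ be a germ of holomorphic symplectic map of $(\mathbb C^{2d},0)$. Assume that it preserves finitely many meromorphic functions whose generic common level sets are isotropic. Then there are holomorphic canonical coordinates in which*
$$\varphi=S\circ\exp(X_h),$$
*where $S$ is linear, symplectic and semisimple, and $h$ is a convergent $S$-invariant Hamiltonian whose vector field has a nilpotent linear part. Moreover an iterate of $\varphi$ is the time-one map of a convergent Hamiltonian which Poisson commutes with the given functions.*

*Proof.* The $\varphi$-invariant meromorphic germs form a field $\mathcal K$ which is closed under the Poisson bracket. Let $F_1,\dots,F_q$ be a maximal family of elements of $\mathcal K$ with independent differentials. For every $c\in\mathcal K$, the form $dc$ is a combination of the $dF_j$. In particular the common kernel of the $dF_j$ is generically isotropic, so it is contained in the span of the Hamiltonian vector fields $X_{F_j}$.

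It follows that the matrix $(\{F_j,F_l\})$ has corank $p=2d-q$. Choose a basis $c^1,\dots,c^p$ of its kernel over $\mathcal K$, and set $X_i=\sum_jc^i_jX_{F_j}$. These vector fields are independent and $\varphi$-invariant, and they annihilate $\mathcal K$.

Each form $\iota_{X_i}\omega$ is a combination of the $dF_j$ with coefficients in $\mathcal K$. Hence both terms of
$$\iota_{[X_i,X_l]}\omega=\mathcal L_{X_i}\iota_{X_l}\omega-\iota_{X_l}\,d\,\iota_{X_i}\omega$$
vanish, and the $X_i$ commute. We have obtained an integrable structure which includes $\omega$ and of which $\varphi$ is a symmetry.

Theorem 2.1.3 applies, and a linear change of variables makes the coordinates canonical. Every element of $\mathfrak g$ preserves $\omega$, so it has a convergent Hamiltonian vanishing at $0$. It also annihilates $\mathcal K$, since it is a combination of the $X_i$. The Hamiltonian $h$ of $N$ is $S$-invariant because $S_*N=N$. ∎

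*Remark.* Since meromorphic data are allowed, Theorem 2.1.3 applies to birational maps which are integrable by rational functions and rational vector fields. It can be used at every fixed point where the map is a local biholomorphism, including the points where the first integrals are indeterminate.

*Remark.* Suppose that $X_1$ is holomorphic and vanishes at $0$. Then $X_1\in\mathfrak g=\mathfrak t\oplus\mathfrak n$, and linearizing $T$ puts $X_1$ in normal form. We thus recover the convergence theorems of [Z1, Z2, Z4], by a proof which does not use the Łojasiewicz inequalities.

### 2.3.2 The role of the hypotheses

The three examples below show that the vector fields cannot be omitted, that they must commute, and that an iterate is needed.

**Example 3.** The map $(x,y)\mapsto(e^x-1,\,y)$ has the first integral $y$. Its logarithm diverges, since I. N. Baker [Ba] proved that the formal iterates of $e^x-1$ of non-integer order diverge. So $n-1$ first integrals alone are not sufficient.

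**Example 4.** This example uses the same mechanism as the binary germs of J. Écalle [Ec]. Let $\lambda=2\pi i$, and consider
$$Y_1=\partial_y,\qquad Y_2=-x^2\partial_x+(\lambda y+x)\,\partial_y .$$
These vector fields are independent over $\mathscr M$, and $[Y_1,Y_2]=\lambda Y_1$. Set
$$\varphi(x,y)=\Big(\frac{x}{1+x},\;y+f(x)\Big),\qquad f(x)=\int_0^1\frac{x\,e^{-\lambda s}}{1+sx}\,ds .$$
The function $f$ is holomorphic and vanishes to second order at $0$, so $\varphi$ is tangent to the identity. An integration by parts gives
$$-x^2f'-\lambda f=\frac{x}{1+x}-x,$$
which says that $\varphi$ preserves $Y_2$. It clearly preserves $Y_1$.

Let $V=\log\varphi$. The equations (1) for $Y_1$ and $Y_2$ hold for $\exp(sV)$ when $s$ is an integer, and their coefficients are polynomial in $s$. So they hold for all $s$, and $V$ commutes with $Y_1$ and $Y_2$. Since $V(x)=-x^2$, we get $V=-x^2\partial_x+v(x)\,\partial_y$ with
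$$x^2v'+\lambda v=x^2.$$
The coefficients of $v$ satisfy $v_2=1/\lambda$ and $v_{m+1}=-m\,v_m/\lambda$ for $m\geq2$. Hence $V$ diverges. In Theorem 2.1.3, the commuting vector fields cannot be replaced by a frame spanning a solvable Lie algebra.

**Example 5.** On $\mathbb C^2$ with the form $dx\wedge dy$, consider $F=x^3+y^3$ and its Hamiltonian vector field. The map $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$, with $\zeta=e^{2\pi i/3}$, is a symmetry. The linear part of an element of $\mathfrak g$ annihilates $x^3+y^3$, so it is zero. Every element of $\exp(\mathfrak g)$ is therefore tangent to the identity, and one cannot take $k=1$ in Theorem 2.1.3.
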